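# Dynamical mean field limit for lattice fermions in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the real time dynamics of the Fermi–Hubbard model on the $d$-dimensional lattice, with hopping of size $d^{-1/2}$. We prove that dynamical mean field theory gives all local correlation functions up to an error $O(d^{-1/2})$, and that the self-energy is local to the same order. The interaction and the time horizon are arbitrary, and the estimates are uniform in the volume. The initial state may be a Fermi sea, a free Gibbs state or a product state. The proof parallels the strategy of Bailleul, Catellier and Delarue for mean field rough differential equations: the finite system is read as the limit equation driven by an empirical set-up, on which the solution depends continuously.

*MSC:* 82C10, 81V74, 60F05. *Keywords:* Hubbard model, dynamical mean field theory, empirical set-up, Wick rule, convergence rate.

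## 1. Introduction

Dynamical mean field theory (DMFT) goes back to the observation of Metzner and Vollhardt [22] that the Hubbard model

$$H=\frac1{\sqrt{2d}}\sum_{|x-y|=1}\sum_{s=1,2}c^*_{xs}c_{ys}+U\sum_x c^*_{x1}c_{x1}c^*_{x2}c_{x2}\tag{1.1}$$

simplifies, without becoming trivial, as the dimension $d$ tends to infinity. The prediction [5, 14, 18, 23] is that each site behaves as one interacting impurity coupled to a Gaussian fermionic bath. The covariance $\Delta$ of the bath and the Green function $G[\Delta]$ of the impurity should be linked by

$$G[\Delta]=(Z^{-1}-\Delta)^{-1}=\int (Z^{-1}-e)^{-1}\varrho(de),\tag{1.2}$$

where $\varrho$ is the density of states and the one-site kernel $Z$ encodes the self-energy. The theory was extended to real time in [13, 25]. It is now a standard tool for correlated electrons; see the reviews [1, 15], and [11] for interaction quenches from the Fermi sea.

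The derivations in this literature count powers of $1/d$ in a perturbation series or in a cumulant expansion [15, 16, 21], without bounding the remainder. On the mathematical side, Lin and Lindsey [20] proved the sparsity of the self-energy for impurity problems. Cancès, Kirsch and Perrin-Roussel [7] studied the solvability of the equations with an approximate impurity solver. The closest limit theorem that we know is due to Farhat, Périce and Petrat [12]. It concerns bosons with hopping of size $1/d$, for which the limit is a one-site equation without a bath. To our knowledge, DMFT has not been proved for the Hubbard model (1.1). We prove its real time form here.

Our strategy parallels, and takes its terminology from, the work [2] of Bailleul, Catellier and Delarue, which builds on Tanaka's trick [26] and on its use by Cass and Lyons [9]; see also [3]. These authors solve the limit equation for a class of inputs, called set-ups, which is so large that the particle system is itself an instance of the limit equation. Convergence then follows from the continuity of the solution map and from a limit theorem for the *empirical set-up*, including its second level.

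We similarly define the impurity problem for baths that need not be Gaussian. Each lattice site then solves this problem exactly, with an empirical bath given by the cavity construction of [15, 16]. The part played in [2] by cross-iterated integrals is played here by the anticommutators of the fields at different times.

Unlike the noises in [2], the fields that make up the bath are not independent. The covariance of two of them is small, but these covariances add up to a quantity of order one. The fermionic central limit theorem [17] therefore does not apply, and we need estimates whose errors are small *relative* to each covariance. We show that the anticommutators are almost scalar in this relative sense, and deduce an approximate Wick rule. This one rule gives both the Gaussian character of the bath and the relation (1.2). Its proof combines commutator bounds in the spirit of [6, 19] with a fermionic form of the Malliavin–Stein method [10, 24].

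Our main result is Theorem 4.4. It gives the rate $d^{-1/2}$ for every coupling and every finite time horizon, and allows several orbitals, inhomogeneous potentials and time dependent fields. Theorem 5.1 shows that the equations in infinite dimension have a unique global solution, to which the lattice dynamics converges. It is a quantum counterpart of the limit theorem [4] for spin glass dynamics. We do not treat Gibbs states of the interacting Hamiltonian at finite temperature, and we do not reach the rate $1/d$ predicted by power counting.

Section 2 describes the model and the kernels that we use. Section 3 deals with the mean field equation. Convergence is proved in Section 4, and infinite dimension is treated in Section 5. Three auxiliary estimates are proved in Appendix A.

**Notations.**

- For operators of definite parity, $[X,Y]$ is the anticommutator if both are odd, and the commutator otherwise.
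- We write $|M|$ for the operator norm of a matrix, and $S\setminus x$ for $S\setminus\{x\}$.
- For a tuple $\tau=(\tau_1,\dots,\tau_n)$, the tuple $\tau^i$ is obtained by deleting $\tau_i$.

## 2. From Fermionic Fields to Causal Kernels

### 2.1. Overview of the Model

Fix a finite set $\Lambda$ of sites, an even number $m$ of flavours and a horizon $T$. Let $\mathfrak A$ be the $C^*$-algebra generated by self-adjoint operators $\gamma_j$, $j=(x,a)\in\Lambda\times\{1,\dots,m\}$, with $[\gamma_j,\gamma_k]=2\delta_{jk}$. Let $\mathfrak A_S$ be the subalgebra generated by the sites of $S$. The maps $\partial_j=\frac12[\gamma_j,\cdot]$ are anticommuting odd derivations, and $\|\partial_jX\|\le\|X\|$. The Hamiltonian is

$$H(t)=\frac i4\sum_{j,k}A_{jk}(t)\gamma_j\gamma_k+\sum_xV_x(t).$$

The matrix $A(t)$ is real and antisymmetric, with $m\times m$ blocks $A_{xy}(t)$ and $A_{xx}=0$. The operator $V_x(t)\in\mathfrak A_{\{x\}}$ is even and self-adjoint. Both are bounded and measurable in $t$.

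The initial state $\omega$ is quasi-free, with $\omega(\gamma_j\gamma_k)=\delta_{jk}+\Gamma_{jk}$, where $\Gamma$ is Hermitian and antisymmetric and $|\Gamma|\le1$. With $\operatorname{tr}$ the normalized trace, this means that

$$\omega=\operatorname{tr}\circ\, e^{\mathsf L},\qquad \mathsf L=\tfrac12\sum_{j,k}\Gamma_{jk}\partial_k\partial_j.\tag{2.1}$$

For $S\subset\Lambda$, the *system $S$* is defined by the terms of $H$ that belong to $\mathfrak A_S$ and by the restriction of $\omega$. Its Heisenberg fields $\gamma_x^S(t)=(\gamma^S_{x,a}(t))_a$ solve

$$\dot\gamma^S_x(t)=\sum_{y\in S}A_{xy}(t)\gamma^S_y(t)+F_x\big(t,\gamma^S_x(t)\big).\tag{2.2}$$

Here $F_x$ is a polynomial whose degree and coefficients are bounded in terms of $m$ and $\|V_x\|$.

### 2.2. Regularity of the Lattice

Set $g_{xx}=1$, and $g_{xy}=|\Gamma_{xy}|$ for $x\ne y$.

**Regularity assumptions.** *We have $\|V_x(t)\|\le\overline V$ and $|A_{xy}(t)|\le h_{xy}$ for a symmetric matrix $h$. There are $\varepsilon\in(0,1]$ and finite constants $(M_\lambda)_{\lambda\ge0}$ such that the matrices $P=e^{\lambda h}$ and $Q=PgP$ satisfy*

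$$Q_{xy}\le M_\lambda(\mathbf 1_{x=y}+\varepsilon)\qquad\text{for all }\lambda\ge0.\tag{2.3}$$

Below, $C$ and $\lambda$ depend only on $m,T,\overline V$ and $(M_\lambda)$, and may increase from line to line. With this convention we have, entry by entry,

$$hP\le P,\qquad PP\le P,\qquad P\le Q,\qquad PQ\le Q,\qquad QP\le Q.$$

There is no such rule for $QQ$, so we shall have to ensure that $g$ is used only once in each product.

**Example 2.1.** Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$, and let $h$ be the adjacency matrix divided by $\sqrt{2d}$. By Lemma A.3, (2.3) holds with $\varepsilon=d^{-1/2}$ and with constants independent of $d$ and $L$ in two cases:

1. $\Gamma$ is block diagonal, as for the Néel state.
2. $L$ is odd, and $\Gamma$ is invariant under translations and signed permutations of the coordinates.

Model (1.1) corresponds to $m=4$, $c_{xs}=(\gamma_{x,2s-1}+i\gamma_{x,2s})/2$ and $A_{xy}=h_{xy}J$, where $J$ is the direct sum of two copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. If the modes of energy $e$ have occupation $f(e)\in[0,1]$, then $\Gamma=(1-2f(h))\otimes iJ$. Thus case 2 contains the Fermi seas and the free Gibbs states.

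### 2.3. Contour Brackets

The Keldysh contour runs from $0$ to $T$ along a forward branch, then back to $0$ along a backward branch. We add one point $\circ$, which will carry the initial correlations. Points other than $\circ$ are called *real*, and $\circ$ counts as earlier than all real times.

Letters $\sigma,\tau$ denote a point together with a flavour. The signed measure $d\sigma$ is $\frac12dt$ on the forward branch, $-\frac12dt$ on the backward branch and a unit mass at $\circ$, times the counting measure on flavours. Its total variation is $\ell=m(T+1)$. Real arguments are always distinct, and kernels are identified when they agree almost everywhere.

The ordered product $\mathsf T[\gamma_{x_1}(\sigma_1)\cdots\gamma_{x_n}(\sigma_n)]$ is antisymmetric in the fields. When the first $l$ fields sit at $\circ$ and the others are in decreasing contour order, it is

$$\partial_{j_1}\cdots\partial_{j_l}\big(\gamma_{j_{l+1}}(t_{l+1})\cdots\gamma_{j_n}(t_n)\big).$$

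We write $\langle\cdots\rangle^S=\omega(\mathsf T[\cdots])$ in the system $S$, and extend this bracket multilinearly. A bracket of fields $\gamma$ has modulus at most $1$. A nonempty bracket vanishes if all its fields sit at $\circ$. The Green function is

$$G^S_{xy}(\sigma,\sigma')=\langle\gamma_x(\sigma)\gamma_y(\sigma')\rangle^S.$$

We also set $\mathbb A_{xy}(\sigma)=A_{xy}(t)$ at a real time $t$, and $\mathbb A_{xy}(\circ)=-\Gamma_{xy}\mathbf 1_{x\neq y}$. This antisymmetric matrix acts on sites and flavours.

Call a function *causal* if it does not depend on the branch of an argument whose time is strictly later than all the others. Brackets are causal, and so are products of causal functions. Since the two branches have opposite measures, the following holds.

**(C)** *In an integral of a causal function, the region where an integration variable is real and carries the latest time contributes zero.*

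### 2.4. Causal Kernels

Let $\mathcal K$ be the space of bounded causal kernels $K(\sigma,\sigma')$ that vanish when both arguments sit at $\circ$. We write $\|K\|_t$ for the supremum of $|K|$ over times up to $t$, including $\circ$, and $\|K\|=\|K\|_T$. Set

$$K*K'(\sigma,\sigma')=\int K(\sigma,\tau)K'(\tau,\sigma')\,d\tau.$$

Let $\mathcal N\subset\mathcal K$ consist of the kernels that depend on neither branch and vanish when either argument sits at $\circ$.

A *lattice kernel* is a matrix $(K_{xy})$ with entries in $\mathcal K$. Its products include the sum over sites, and a family $(Z_x)$ is regarded as a diagonal matrix. We write $K=\mathcal O(\delta)$ if

$$K=K'+K'',\qquad \|K'_{xy}\|\le C\delta P_{xy},\qquad K''_{xy}\in\mathcal N,\quad\|K''_{xy}\|\le C\delta Q_{xy}.$$

The next lemma is a quantitative form of the Langreth rules [1].

**Lemma 2.2.**

*(a) The space $\mathcal K$ is an algebra, and $\|K_0*\cdots*K_n\|_t\le \frac{C^n}{n!}\prod_i\|K_i\|_t$. In particular $1+K$ is invertible for every $K\in\mathcal K$. In such a product, at most one integration variable can sit at $\circ$.*

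*(b) If $K=\mathcal O(\delta)$ and $\widetilde K=\mathcal O(\widetilde\delta)$, then $K*\widetilde K$ and $K\mathbb A*\widetilde K$ are $\mathcal O(\delta\widetilde\delta)$. Moreover $\|(\mathbb AK\mathbb A)_{xx}\|\le C\delta$.*

*Proof.* (a) By (C), $\mathcal K$ is an algebra and only times up to $t$ contribute to the norm. This remains true if the integration is restricted to real points. Two variables at $\circ$ enclose an element of $\mathcal K$ evaluated at $(\circ,\circ)$, which is zero.

Consider $n$ real variables. If one of them is later than both its neighbours, changing its branch changes only the sign of the measure. So only times that first decrease and then increase contribute. They fill a set of volume at most

$$\sum_{p=0}^n\frac{T^n}{p!(n-p)!}=\frac{(2T)^n}{n!}.$$

If one variable sits at $\circ$, apply this bound on each side of it.

(b) Let $N\in\mathcal N$ and $K_0\in\mathcal K$. In $N*K_0(\sigma,\sigma')$, the variables $\tau$ later than $\sigma'$ cancel. Hence $N*K_0\in\mathcal N$, and likewise $K_0*N\in\mathcal N$. Also $\mathcal N*\mathcal N=0$.

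The real part of the integral defining $K\mathbb A*\widetilde K$ is thus the sum of a term bounded by $C\delta\widetilde\delta\,PhP$ and a term in $\mathcal N$ bounded by $C\delta\widetilde\delta\,(QhP+PhQ)$. The contribution of $\circ$ is $K'(\cdot,\circ)\mathbb A(\circ)\widetilde K'(\circ,\cdot)$. It lies in $\mathcal N$ and is bounded by $C\delta\widetilde\delta\,PgP$. The product $K*\widetilde K$ is treated in the same way.

Finally, $(\mathbb AK\mathbb A)_{xx}$ is bounded by $C\delta(hQh)_{xx}$ at two real arguments, and by $C\delta(gPh)_{xx}$ if one of them sits at $\circ$. ∎

## 3. Analysis of the Mean Field Equation

### 3.1. Set-Ups and Continuity of the Solution Map

**Definition 3.1.** A *set-up* is a sequence $\mu=(\mu_n)_{n\ge0}$ of antisymmetric functions of $n$ arguments, with $\mu_0=1$ and $\sum_n\ell^n\|\mu_n\|_\infty/n!<\infty$. The solution of the impurity problem at $x$ driven by $\mu$ is

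$$\mathcal S_x[\mu](\sigma_1,\dots,\sigma_k)=\sum_{n\ge0}\frac1{n!}\int\mu_n(\tau)\,\big\langle\gamma_x(\tau_n)\cdots\gamma_x(\tau_1)\gamma_x(\sigma_1)\cdots\gamma_x(\sigma_k)\big\rangle^{\{x\}}d\tau.$$

Since brackets are bounded by $1$, the solution map is Lipschitz continuous, uniformly in $k$:

$$\big|\mathcal S_x[\mu]-\mathcal S_x[\mu']\big|\le\mathbf d(\mu,\mu'):=\sum_n\frac{\ell^n}{n!}\|\mu_n-\mu_n'\|_\infty.\tag{3.1}$$

An antisymmetric $\Delta\in\mathcal K$ defines a *Gaussian* set-up $\mu^\Delta$. For even $n$, $\mu^\Delta_n(\tau)$ is the Pfaffian of $(-\Delta(\tau_i,\tau_j))_{i,j}$, and $\mu^\Delta_n=0$ for odd $n$. A Pfaffian has at most $\sqrt{n!}$ terms, so $\Delta\mapsto\mu^\Delta$ is Lipschitz on bounded sets.

The series $\mathcal S_x[\mu^\Delta]$ is the hybridization expansion of the usual impurity model with bath $\Delta$. We denote its two-point function by $G_x[\Delta]$. It belongs to $\mathcal K$ by (C).

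### 3.2. Solving the Equation

Let $\Delta=(\Delta_x)_{x\in\Lambda}$ be a family of antisymmetric kernels in $\mathcal K$, and write $\|\Delta\|_t=\max_x\|\Delta_x\|_t$. With $G_x=G_x[\Delta_x]$, define

$$Z_x=(1+G_x*\Delta_x)^{-1}*G_x,\qquad \overline G^S=\sum_{n\ge0}Z*(\mathbb AZ)^{*n},\qquad\Phi(\Delta)_x=\big(\mathbb A\,\overline G^{\Lambda\setminus x}\mathbb A\big)_{xx}.\tag{3.2}$$

In $\overline G^S$, all sites are restricted to $S$. The three kernels are antisymmetric.

By Lemma 2.2(a), the part $G^0$ of $\overline G^S$ in which all variables are real satisfies $\|G^0_{xy}\|\le CP_{xy}$. The rest is $G^0(\cdot,\circ)\mathbb A(\circ)G^0(\circ,\cdot)$. Hence $\overline G^S=\mathcal O(1)$, with constants that now also depend on a bound for $\|\Delta\|$.

**Definition 3.2.** A *solution of the DMFT equation* is such a family with $\Phi(\Delta)=\Delta$.

Let us relate this to (1.2). The kernel $\overline G=\overline G^\Lambda$ is a sum over walks. Cutting a closed walk at its last intermediate visit to $x$ gives

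$$\begin{aligned}\overline G_{xx}&=Z_x+\overline G_{xx}*\Phi(\Delta)_x*Z_x,\\ (\mathbb A\overline G\mathbb A)_{xx}&=\big(1+(\mathbb A\overline G)_{xx}\big)*\Phi(\Delta)_x.\end{aligned}\tag{3.3}$$

Since $G_x=Z_x+G_x*\Delta_x*Z_x$, a solution satisfies $\overline G_{xx}=G_x$. Formally, $G_x=(Z_x^{-1}-\Delta_x)^{-1}$ and $\overline G=(Z^{-1}-\mathbb A)^{-1}$. So $\overline G$ is the lattice Green function whose self-energy is local and equal to that of the impurities.

**Proposition 3.3.** *For every $R$ there is a constant $C_R$ with the following properties.*

*(a) If $\|\Delta\|,\|\widetilde\Delta\|\le R+1$, then*

$$\|\Phi(\Delta)-\Phi(\widetilde\Delta)\|_t\le C_R\int_0^t\|\Delta-\widetilde\Delta\|_s\,ds.\tag{3.4}$$

*The corresponding kernels $\overline G^S$ differ by $\mathcal O(\|\Delta-\widetilde\Delta\|)$.*

*(b) If $\|\Delta\|\le R$ and $\|\Phi(\Delta)-\Delta\|\le\delta\le e^{-C_RT}$, then the DMFT equation has a unique solution $\overline\Delta$, and $\|\overline\Delta-\Delta\|\le\delta e^{C_RT}$.*

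*Proof.* Let $I$ denote the integral in (3.4). Since both kernels vanish at $(\circ,\circ)$, the double integral of $|\Delta_x-\widetilde\Delta_x|$ against $|d\tau||d\tau'|$, over times up to $t$, is at most $CI$. Expanding the Pfaffians and using (C) gives $\|G_x-\widetilde G_x\|_t\le CI$. Next,

$$(1+G_x*\Delta_x)*(Z_x-\widetilde Z_x)=(G_x-\widetilde G_x)*(1-\widetilde\Delta_x*\widetilde Z_x)-G_x*(\Delta_x-\widetilde\Delta_x)*\widetilde Z_x,$$

so $\|Z-\widetilde Z\|_t\le CI$. The difference of the two lattice kernels is

$$(1+\overline G^S[\Delta]\mathbb A)*(Z-\widetilde Z)*(1+\mathbb A\overline G^S[\widetilde\Delta]).$$

Lemma 2.2(b), applied with $t$ in place of $T$, proves (a).

For (b), induction shows that $\|\Phi^{n+1}(\Delta)-\Phi^n(\Delta)\|_t\le\delta(C_Rt)^n/n!$, and that the iterates stay within distance $1$ of $\Delta$. They converge to a solution. Uniqueness follows from (3.4) and Gronwall's lemma. ∎

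## 4. Lattice System and Mean Field Limit

### 4.1. Empirical Set-Up

The field that acts on the site $x$ is

$$\eta_x(\tau)=\sum_y\gamma_y(\tau)\,\mathbb A_{yx}(\tau),$$

where the sum runs over the system under consideration.

A real linear combination of the $\gamma_j(t)$ at one time has norm equal to the Euclidean norm of its coefficients. Hence $\|\eta_x(\tau)\|^2\le(h^2)_{xx}\le C$ at real $\tau$. For the same reason, and because $|\Gamma|\le1$, the derivations $\eta_x(\circ)$ are contractions.

For $x\in S$, the *empirical set-up* and its covariance are

$$\mu^{S,x}_n(\tau)=\langle\eta_x(\tau_1)\cdots\eta_x(\tau_n)\rangle^{S\setminus x},\qquad\Delta^S_x=-\mu_2^{S,x}=\big(\mathbb AG^{S\setminus x}\mathbb A\big)_{xx}.$$

We have $|\mu^{S,x}_n|\le C^n$, so this is a set-up.

**Proposition 4.1.** *Let $\mathcal X$ be a word in the fields of $x$, and $\mathcal Y$ a word in the fields of $S\setminus x$. Then*

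$$\langle\mathcal Y\mathcal X\rangle^S=\sum_{n\ge0}\frac1{n!}\int\langle\mathcal Y\,\eta_x(\tau_1)\cdots\eta_x(\tau_n)\rangle^{S\setminus x}\,\langle\gamma_x(\tau_n)\cdots\gamma_x(\tau_1)\mathcal X\rangle^{\{x\}}\,d\tau.\tag{4.1}$$

*In particular, the correlation functions at $x$ are exactly $\mathcal S_x[\mu^{S,x}]$.*

*Proof.* The part $W$ of the Hamiltonian that couples $x$ to $S\setminus x$ satisfies $-iW=\frac12\eta_x\cdot\gamma_x$. Its Dyson series converges in norm. It inserts $\exp\int\eta_x\cdot\gamma_x\,d\tau$, integrated over real points, in the ordered product of the decoupled fields.

By (2.1), the state on $\mathfrak A_S$ is $\omega'\circ\exp(\eta_x(\circ)\cdot\gamma_x(\circ))$, where $\omega'$ is the product of its restrictions to $x$ and to $S\setminus x$. This supplies the contribution of $\circ$ to the same exponential.

Under $\mathsf T$, we have $\prod_i\eta_x(\tau_i)\gamma_x(\tau_i)=\eta_x(\tau_1)\cdots\eta_x(\tau_n)\gamma_x(\tau_n)\cdots\gamma_x(\tau_1)$. The decoupled fields of $x$ anticommute with those of $S\setminus x$, and the derivations of each part annihilate the algebra of the other. Hence both $\mathsf T$ and $\omega'$ factorize. ∎

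### 4.2. Approximate Wick Rule

In this subsection we work in a system $S$ that does *not* contain $x$, and we write $\eta=\eta_x$. For $X\in\mathfrak A_S$ of definite parity, set

$$|X|_v=\max_a\|\partial_{v,a}X\|,\qquad N(X)=\sum_{v\in S}Q_{xv}|X|_v,\qquad N^+(X)=N(X)+\sup_{\tau\text{ real}}\|[\eta(\tau),X]\|.$$

The value of $\lambda$ in $N$ is fixed once and for all, large enough for (4.3) below. We have

$$N(XY)\le N(X)\|Y\|+\|X\|N(Y),\qquad\|\eta(\circ)X\|\le CN(X).$$

The next lemma says that the second level of the set-up is almost scalar.

**Lemma 4.2.** *For $u,w\in S$, any flavours and any real times, the operator $R=[\gamma_u(s),\gamma_w(t)]$ satisfies*

$$\|R\|\le CP_{uw},\qquad N^+(R)\le C\varepsilon P_{uw}.$$

*Proof.* By Lemma A.1, the first bound holds and $N^+(R)\le C\sum_{z\in S}Q_{xz}P_{uz}P_{wz}$. Since $x\notin S$, (2.3) gives $Q_{xz}\le C\varepsilon$ in this sum. ∎

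For $y\in S$, the defect in Wick's rule is

$$\mathfrak e_y(\sigma;\tau)=\langle\gamma_y(\sigma)\eta(\tau_1)\cdots\eta(\tau_n)\rangle^S-\sum_{i=1}^n(-1)^{i-1}\langle\gamma_y(\sigma)\eta(\tau_i)\rangle^S\Big\langle\prod_{j\ne i}\eta(\tau_j)\Big\rangle^S.\tag{4.2}$$

For real $\sigma$, let $\mathfrak e_y^{\rm fr}$ be the same expression with $\gamma_y(\sigma)$ placed in front. This means that it is ordered as if it came last on the contour, while its time is unchanged. For $\sigma$ at $\circ$, set $\mathfrak e^{\rm fr}_y=0$. The function $\mathfrak e^{\rm fr}_y$ does not depend on the branch of $\sigma$, and it is causal in $\tau$ alone.

**Proposition 4.3.** *We have*

$$|\mathfrak e_y^{\rm fr}|\le C^{n+1}\varepsilon Q_{xy},\qquad|\mathfrak e_y-\mathfrak e_y^{\rm fr}|\le C^{n+1}\varepsilon P_{xy}.$$

*Proof.* Let $n\ge1$, the case $n=0$ being trivial by parity. By antisymmetry we may assume that $\tau_1,\dots,\tau_l$ sit at $\circ$ and that the others are in decreasing contour order. Write $D_i=\eta(\tau_i)$ for $i\le l$, $\psi_i=\eta(\tau_i)$ for $i>l$, and

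$$Y(\tau)=D_1\cdots D_l(\psi_{l+1}\cdots\psi_n).$$

Then $\|Y(\tau)\|\le C^n$. Lemma A.1 and Leibniz' rule give $|Y(\tau)|_v\le C^nP_{xv}$. By Lemma A.2, every even $R$ therefore satisfies

$$\big|\omega(RY(\tau))-\omega(R)\,\omega(Y(\tau))\big|\le C^nN(R).\tag{4.3}$$

We also use the following fact.

**(M)** *If an even operator $R$ is inserted among the $\psi_i$, moving it to the left of all the $\psi_i$ and all the $D_i$ changes the result by at most $C^nN^+(R)$ in norm.*

Indeed, each commutator with a $\psi_i$ is bounded by $N^+(R)$. Since the $D_i$ are anticommuting contractions, each term of Leibniz' formula in which $R$ is differentiated is bounded by $C^nN(R)$.

**Step 1.** Let $k=(v,a)$ with $v\in S$. For $i>l$, Lemma 4.2 gives $\|\partial_k\psi_i\|\le CP_{xv}$ and $N^+(\partial_k\psi_i)\le C\varepsilon P_{xv}$. Leibniz' rule and (M) yield, in norm,

$$\partial_kY(\tau)=\sum_{i>l}(-1)^{i-1}(\partial_k\psi_i)\,Y(\tau^i)+O(C^n\varepsilon P_{xv}).\tag{4.4}$$

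Take $v=y$, apply $\omega$ and use (4.3). This proves the statement when $\sigma$ sits at $\circ$.

**Step 2.** Let $\phi=\gamma_y(\sigma)$ with $\sigma$ real. With $\phi$ in front, the ordered product is

$$(-1)^lD_1\cdots D_l(\phi\,\psi_{l+1}\cdots\psi_n)=\phi Y(\tau)-\sum_{i\le l}(-1)^{i-1}(D_i\phi)Y(\tau^i)+O(C^n\varepsilon Q_{xy}).$$

The remainder collects the terms with at least two derivations on $\phi$. It has the stated size because Lemma 4.2 gives $N(D_i\phi)\le C\varepsilon(gP)_{xy}$. By (4.3), the expectation of the sum gives the terms $i\le l$ of Wick's rule, up to $O(C^n\varepsilon Q_{xy})$.

It remains to treat $\omega(\phi Y(\tau))$. Since $\omega(\phi)=0$, Lemma A.2 gives

$$\omega(\phi X)=\sum_k\omega(W_k\,\partial_kX),\qquad W_k=\sum_j(\delta_{jk}+\Gamma_{jk})\int_0^1\mathcal M_\theta\,\partial_j\phi\,d\theta,$$

for every $X\in\mathfrak A_S$. The map $\mathcal M_\theta$ increases neither the norm nor $N$. So, for $k=(v,a)$, Lemma 4.2 gives

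$$\|W_k\|\le C(Pg)_{yv},\qquad N(W_k)\le C\varepsilon(Pg)_{yv}.$$

Insert (4.4) and set $\Theta_i=\sum_kW_k\,\partial_k\psi_i$. We get

$$\omega(\phi Y(\tau))=\sum_{i>l}(-1)^{i-1}\omega\big(\Theta_iY(\tau^i)\big)+O(C^n\varepsilon Q_{xy}).$$

Now $\omega(\Theta_i)=\omega(\phi\psi_i)$ and $N(\Theta_i)\le C\varepsilon(PgP)_{xy}$. Another use of (4.3) proves the bound on $\mathfrak e^{\rm fr}_y$.

**Step 3.** The true ordered product is obtained by moving $\phi$ past those $\psi_i$ that come after it on the contour. Each of them adds a term in which $\psi_i$ is replaced by $-[\phi,\psi_i]$, with the sign $(-1)^{i-1}$.

By Lemma 4.2, $N^+([\phi,\psi_i])\le C\varepsilon P_{xy}$. By (M) and (4.3), this term has expectation

$$-(-1)^{i-1}\omega([\phi,\psi_i])\,\omega(Y(\tau^i))+O(C^n\varepsilon P_{xy}).$$

On the other hand, $-\omega([\phi,\psi_i])$ is exactly the change of the pair bracket $\langle\phi\,\psi_i\rangle$. The main terms therefore cancel in $\mathfrak e_y-\mathfrak e^{\rm fr}_y$. ∎

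### 4.3. Convergence

**Theorem 4.4.** *We make the following assumptions.*

*(a) The Hamiltonian and the initial state are as in Subsection 2.1, on a given interval $[0,T]$.*

*(b) The Regularity assumptions hold.*

*Then there are $\varepsilon_0>0$, $C$ and $\lambda$, depending only on $m,T,\overline V$ and $(M_\lambda)$, such that the following holds for $\varepsilon\le\varepsilon_0$. The DMFT equation has a unique solution $\overline\Delta$, and $\|\overline\Delta\|\le C$. For all $x$, $k$ and $\sigma_1,\dots,\sigma_k$,*

$$\Big|\langle\gamma_x(\sigma_1)\cdots\gamma_x(\sigma_k)\rangle^\Lambda-\mathcal S_x[\mu^{\overline\Delta_x}](\sigma_1,\dots,\sigma_k)\Big|\le C\varepsilon.\tag{4.5}$$

*The lattice kernel $\overline G^\Lambda$ built from $\overline\Delta$ satisfies, for all $x,y$,*

$$\|G^\Lambda_{xy}-\overline G^\Lambda_{xy}\|\le C\varepsilon Q_{xy}.\tag{4.6}$$

**Remark 4.5.**

- In Example 2.1 we have $\varepsilon=d^{-1/2}$, and the constants do not depend on the volume. Neither $U$ nor $T$ is assumed to be small.
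- Letting times merge in (4.5) gives all one-site observables, such as the double occupancy.
- The a priori bound on $G_{xy}^\Lambda$ is $CQ_{xy}$, so (4.6) is a relative estimate. It is the precise sense in which the self-energy is local.
- Chaos propagates: by Lemmas A.1 and A.2, given polynomials in the fields of two distinct sites have covariance $O(\varepsilon)$.
- Arbitrary products of even one-site states are covered. Such a state is the restriction of a vector of even parity for $2m$ flavours, and this vector is the image of the Fock vacuum by an even unitary. Let $V_x$ generate that unitary during a preliminary interval on which $A=0$. Then $\mathbb A$ vanishes at $\circ$, on this interval and on the extra flavours, so these drop out of the equations.

*Proof.* We show that the empirical set-up is almost Gaussian, and that its covariance almost solves the DMFT equation.

**Step 1.** Let $x\in S$, and apply Proposition 4.3 in $S\setminus x$. Multiply (4.2) by $\mathbb A_{yx}(\sigma)$ and sum over $y$. The resulting defect is at most $C^{n+1}\varepsilon(hQ)_{xx}$ for real $\sigma$, and at most $C^{n+1}\varepsilon(gP)_{xx}$ at $\circ$. Hence $\mu=\mu^{S,x}$ satisfies

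$$\Big|\mu_{n+1}(\sigma,\tau)-\sum_i(-1)^{i-1}\mu_2(\sigma,\tau_i)\mu_{n-1}(\tau^i)\Big|\le C^{n+1}\varepsilon.\tag{4.7}$$

Pfaffians satisfy this recursion exactly. The supremum $r_n$ of $|\mu_n-\mu_n^{\Delta_x^S}|$ therefore obeys $r_n\le C(n-1)r_{n-2}+C^n\varepsilon$, whence $r_n\le\varepsilon C^n\sqrt{n!}$. By (3.1) and Proposition 4.1,

$$\mathbf d\big(\mu^{S,x},\mu^{\Delta^S_x}\big)\le C\varepsilon,\qquad \|G^S_{xx}-G_x[\Delta^S_x]\|\le C\varepsilon.\tag{4.8}$$

Next take $\mathcal Y=\eta_x(\sigma)$ and $\mathcal X=\gamma_x(\sigma')$ in (4.1), and insert (4.7). By antisymmetry, the $n$ terms of Wick's rule have the same integral. We obtain $\langle\eta_x(\sigma)\gamma_x(\sigma')\rangle^S=\mu_2*G^S_{xx}(\sigma,\sigma')+O(\varepsilon)$. After transposition, this reads

$$\|(G^S\mathbb A)_{xx}-G^S_{xx}*\Delta^S_x\|\le C\varepsilon.\tag{4.9}$$

**Step 2.** Let $y\in S\setminus x$ and $B_{yx}=(G^{S\setminus x}\mathbb A)_{yx}$. Apply (4.1) first with $(\mathcal Y,\mathcal X)=(\gamma_y(\sigma),\gamma_x(\sigma'))$, then with $(\mathcal Y,\mathcal X)=(\gamma_y(\sigma)\eta_x(\sigma'),1)$. Inserting (4.2) and resumming with (4.1) gives

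$$\begin{aligned}G^S_{yx}&=B_{yx}*G^S_{xx}+E^1_{yx},\\ (G^S\mathbb A)_{yx}&=B_{yx}*\big(1+(G^S\mathbb A)_{xx}\big)+E^2_{yx},\end{aligned}\tag{4.10}$$

where

$$\begin{aligned}E^1_{yx}(\sigma,\sigma')&=\sum_n\frac1{n!}\int\mathfrak e_y(\sigma;\tau)\,\langle\gamma_x(\tau_n)\cdots\gamma_x(\tau_1)\gamma_x(\sigma')\rangle^{\{x\}}d\tau,\\ E^2_{yx}(\sigma,\sigma')&=\sum_n\frac1{n!}\int\mathfrak e_y(\sigma;\sigma',\tau)\,\langle\gamma_x(\tau_n)\cdots\gamma_x(\tau_1)\rangle^{\{x\}}d\tau.\end{aligned}$$

Both belong to $\mathcal K$, by (4.10). We claim that they are $\mathcal O(\varepsilon)$.

By Proposition 4.3, replacing $\mathfrak e_y$ by $\mathfrak e_y^{\rm fr}$ changes them by $O(\varepsilon P_{xy})$ and leaves kernels of size $O(\varepsilon Q_{xy})$. It suffices to check that these kernels lie in $\mathcal N$. They do not depend on the branch of $\sigma$, and they vanish for $\sigma$ at $\circ$. Their integrands are causal in $(\sigma',\tau)$, so by (C) we may discard all $\tau_i$ later than $\sigma'$. The kernels are thus independent of the branch of $\sigma'$.

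If $\sigma'$ sits at $\circ$, so do all the remaining $\tau_i$, and the one-site brackets vanish. The only exception is the term $n=0$ of $E^2$. This term is zero because the defect vanishes when there is a single field $\eta$. The claim follows.

**Step 3.** Let $\Delta=(\Delta^\Lambda_x)_x$. We have $\|\Delta\|\le C$, and we build $G_x$, $Z_x$ and $\overline G^S$ from $\Delta$ by (3.2). Let $S$ be $\Lambda$, or $\Lambda\setminus o$ for some site $o$.

Let $x\ne o$. By the third bound of Lemma A.1, removing $o$ from the system $\Lambda\setminus x$ changes the real time fields $\eta_x$ by at most $CP_{xo}$. It changes the derivations $\eta_x(\circ)$ by at most $Cg_{xo}$. Hence $\|\Delta^S_x-\Delta_x\|\le C\varepsilon$ for $x\in S$.

Consider the defect in Dyson's equation,

$$E=G^S-Z-G^S\mathbb A*Z.$$

By (4.8) and (4.9), $G^S_{xx}=G_x+O(\varepsilon)$ and $(G^S\mathbb A)_{xx}=G_x*\Delta_x+O(\varepsilon)$. Since $G_x=Z_x+G_x*\Delta_x*Z_x$, we get $\|E_{xx}\|\le C\varepsilon$. For $y\ne x$, (4.10) gives

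$$E_{yx}=B_{yx}*E_{xx}+E^1_{yx}-E^2_{yx}*Z_x.$$

We have $G^{S\setminus x}=\mathcal O(1)$. Indeed, the kernel $\omega(\gamma_y(t)\gamma_w(t'))$, extended by zero at $\circ$, lies in $\mathcal N$ and is at most $CQ_{yw}$ by Lemmas A.1 and A.2. It differs from $G^{S\setminus x}_{yw}$ by expectations of anticommutators, which are at most $CP_{yw}$.

Lemma 2.2(b) and Step 2 now give $E=\mathcal O(\varepsilon)$. Iterating the equation $G^S=Z+E+G^S\mathbb A*Z$, we conclude that

$$G^S-\overline G^S=E+E\mathbb A*\overline G^S=\mathcal O(\varepsilon).\tag{4.11}$$

**Step 4.** Take $S=\Lambda\setminus o$ in (4.11). By Lemma 2.2(b),

$$\|\Delta_o-\Phi(\Delta)_o\|=\big\|\big(\mathbb A(G^{\Lambda\setminus o}-\overline G^{\Lambda\setminus o})\mathbb A\big)_{oo}\big\|\le C\varepsilon.$$

For small $\varepsilon$, Proposition 3.3(b) provides the unique solution $\overline\Delta$, with $\|\overline\Delta-\Delta\|\le C\varepsilon$. Together with (4.8), this gives $\mathbf d(\mu^{\Lambda,x},\mu^{\overline\Delta_x})\le C\varepsilon$.

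Estimate (4.5) follows from Proposition 4.1 and the continuity (3.1) of the solution map. Estimate (4.6) follows from (4.11) with $S=\Lambda$ and from Proposition 3.3(a). ∎

## 5. Infinite Dimension

Consider the torus of Example 2.1, with any odd $L=L(d)\ge3$. Let each $V_x(t)$ be a copy of one operator $V(t)$. Let $A_{xy}(t)=h_{xy}J(t)$, with $J(t)$ real and antisymmetric and $|J(t)|\le1$.

Let $\Gamma=\nu(h)$, where $\nu$ is an almost everywhere continuous Borel function whose values are Hermitian antisymmetric $m\times m$ matrices of norm at most $1$. The Fermi sea is of this form.

Let $\varrho$ be a probability measure on $\mathbb R$ with all exponential moments, and set $\overline\nu=\int\nu\,d\varrho$. Define $\mathsf a(e)=eJ(t)$ at real points, and $\mathsf a(e)=\overline\nu-\nu(e)$ at $\circ$. Compute the one-site brackets in the quasi-free state with matrix $\overline\nu$. This defines $\mathcal S$, $G[\Delta]$ and $Z$ for a single kernel $\Delta$. Set

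$$\overline G(e)=\sum_{n\ge0}Z*(\mathsf a(e)Z)^{*n},\qquad \Phi_\varrho(\Delta)=\Big(1+\int\mathsf a\overline G\,d\varrho\Big)^{-1}*\int\mathsf a\overline G\mathsf a\,d\varrho.$$

**Theorem 5.1.** *Let $\varrho$ be the standard Gaussian measure. For every $T$, the equation $\Phi_\varrho(\Delta)=\Delta$ has a unique antisymmetric solution $\Delta^\infty\in\mathcal K$. It satisfies*

$$G[\Delta^\infty]=\int\overline G(e)\,\varrho(de),$$

*which is (1.2). As $d\to\infty$, the brackets $\langle\gamma_x(\sigma_1)\cdots\gamma_x(\sigma_k)\rangle^\Lambda$ converge to $\mathcal S[\mu^{\Delta^\infty}](\sigma_1,\dots,\sigma_k)$, uniformly in $k$ and in the arguments.*

*Proof.* Let $\varrho_d$ be the spectral measure of $h$ at a site. By the spectral theorem and the second identity in (3.3), $\Phi$ coincides with $\Phi_{\varrho_d}$ on constant families. The solution $\overline\Delta^{(d)}$ given by Theorem 4.4 is constant, by uniqueness, and it is bounded uniformly in $d$.

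The measure $\varrho_d$ is the law of $(2d)^{-1/2}\sum_{i\le d}2\cos\theta_i$, where the $\theta_i$ are independent and uniform on the $L$-th roots of unity. Each $2\cos\theta_i$ is bounded and centred, with variance $2$. So $\varrho_d$ converges weakly to $\varrho$, and its exponential moments are bounded by (2.3). In particular $\overline\nu$ converges, and so do the one-site brackets, uniformly.

By Lemma 2.2(a), $\overline G(e)$ is a power series in $e$ whose $n$-th coefficient is at most $C^{n+1}/n!$ and is affine in $\overline\nu-\nu(e)$. Hence $\Phi_{\varrho_d}\to\Phi_\varrho$ uniformly on bounded sets.

It follows that $\Phi_\varrho$ preserves antisymmetry and satisfies (3.4), and that $\|\Phi_\varrho(\overline\Delta^{(d)})-\overline\Delta^{(d)}\|\to0$. The proof of Proposition 3.3(b) gives existence and uniqueness of $\Delta^\infty$, together with $\overline\Delta^{(d)}\to\Delta^\infty$. It remains to pass to the limit in (4.5) and in the identity $\overline G_{xx}=G_x$. ∎

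## Appendix A. Auxiliary Estimates

### A.1. Propagation Bounds

**Lemma A.1.** *In any system $S$, for all sites of $S$, all flavours and all real times,*

$$\|[\gamma_u(s),\gamma_w(t)]\|\le CP_{uw},\qquad\big\|[\gamma_v(r),[\gamma_u(s),\gamma_w(t)]]\big\|\le C\sum_{z\in S}P_{vz}P_{uz}P_{wz}.$$

*Moreover $\|\gamma^S_w(t)-\gamma^{S\setminus o}_w(t)\|\le CP_{wo}$ for $w\ne o$.*

*Proof.* Suppose that bounded nonnegative functions $(\varphi_w)$ satisfy

$$\varphi_w(t)\le b_w+C\Big|\int_s^t(\varphi+h\varphi)_w\Big|.$$

Iteration then gives $\varphi(t)\le CPb$. We use this three times, recalling that all fields have norm $1$.

First apply the derivation $\delta=[\gamma_u(s),\cdot]$ to (2.2). By Leibniz' rule, the inequality holds for $\varphi_w=\max_a\|\delta\gamma_{w,a}\|$, with $b_w=2\cdot\mathbf 1_{w=u}$.

Next apply $\delta'\delta$, with $\delta'=[\gamma_v(r),\cdot]$. The value at $t=s$ is zero, because $\delta\gamma_w(s)$ is scalar. The terms in which $\delta$ and $\delta'$ fall on different factors of $F_w$ give $b_w=CP_{vw}P_{uw}\mathbf 1_{w\in S}$.

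Finally, subtract the equations of the systems $S$ and $S\setminus o$. The inequality holds for the difference, with $s=0$ and $b_w=Ch_{wo}$. ∎

### A.2. A Covariance Formula

The maps below form the fermionic Ornstein–Uhlenbeck semigroup; see [8] for the tracial case.

**Lemma A.2.** *There are parity preserving contractions $(\mathcal M_\theta)_{0\le\theta\le1}$ of $\mathfrak A_S$ such that $\partial_j\mathcal M_\theta=\theta\mathcal M_\theta\partial_j$ and*

$$\omega(XY)-\omega(X)\omega(Y)=\pm\sum_{j,k}(\delta_{jk}+\Gamma_{jk})\int_0^1\omega\big(\mathcal M_\theta(\partial_jX)\,\partial_kY\big)\,d\theta,$$

*with the sign $+$ for odd $X$ and $-$ for even $X$. In particular, the left-hand side is at most $C\sum_{v,w}g_{vw}|X|_v|Y|_w$ in modulus.*

*Proof.* Adjoin a copy $\gamma'$ of the fields, in the product state. Define $\mathcal M_\theta$ by substituting $\theta\gamma+\sqrt{1-\theta^2}\,\gamma'$ for $\gamma$, and then taking the partial expectation in $\gamma'$. The first operation is a $*$-homomorphism and the second is unital and completely positive. So $\mathcal M_\theta$ is a contraction, and the commutation relation is clear.

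For a monomial $\gamma_I$ with $n$ distinct indices, set ${:}\gamma_I{:}=e^{-\mathsf L}\gamma_I$. By (2.1), $\mathcal M_\theta$ acts as $e^{(1-\theta^2)\mathsf L}$ followed by the dilation $\gamma_I\mapsto\theta^n\gamma_I$. Hence $\mathcal M_\theta\,{:}\gamma_I{:}=\theta^n\,{:}\gamma_I{:}$.

By bilinearity, it suffices to take $X={:}\gamma_{j_n}\cdots\gamma_{j_1}{:}$ and $Y={:}\gamma_{k_1}\cdots\gamma_{k_p}{:}$ with $n,p\ge1$. Wick's theorem gives

$$\omega(XY)=\mathbf 1_{n=p}\det\big(\delta_{j_ak_b}+\Gamma_{j_ak_b}\big)_{a,b}.$$

The $\partial_j$ commute with $\mathsf L$. Expanding the determinant along each of its $n$ rows therefore gives

$$\sum_{j,k}(\delta_{jk}+\Gamma_{jk})\,\omega(\partial_jX\,\partial_kY)=(-1)^{n-1}n\,\omega(XY).$$

We conclude with $\int_0^1\theta^{n-1}d\theta=1/n$. ∎

### A.3. The Hypercubic Lattice

**Lemma A.3.** *In both cases of Example 2.1, (2.3) holds with $\varepsilon=d^{-1/2}$, uniformly in $d$ and $L$.*

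*Proof.* The matrix $e^{\lambda h}$ is the $d$-th tensor power of $e^{sa}$, where $s=\lambda/\sqrt{2d}$ and $a$ is the adjacency matrix of the cycle. The diagonal entries of $e^{sa}$ lie in $[1,1+2s^2e^{2s}]$. The other entries are at most $2se^{2s}$, and do not exceed the diagonal ones. Hence, for $p\in\{0,1,2\}$,

$$(e^{\lambda h})_{xy}\le C_\lambda d^{-p/2}\quad\text{if $x$ and $y$ differ in at least $p$ coordinates}.\tag{A.1}$$

This settles case 1, where $g$ is the identity.

In case 2, $g$ commutes with $h$, so $Q=e^{2\lambda h}g$. Since $|\Gamma|\le1$, we have $\sum_vg_{v0}^2\le1+m$. The Cauchy–Schwarz inequality bounds $Q_{00}$.

Let $y\neq0$ have $r$ nonzero coordinates, and let $O$ be its orbit under signed permutations. As $L$ is odd, $|O|\ge2^r\binom dr\ge d(r+1)/2$. At most $r$ points of $O$ differ from $y$ in exactly one coordinate. The value $Q_{y'0}$ is the same for all $y'\in O$. Averaging over $O$, then using the Cauchy–Schwarz inequality and (A.1), we get

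$$Q_{y0}^2\le\frac{1+m}{|O|}\sum_{y'\in O}(e^{4\lambda h})_{yy'}\le C_\lambda\Big(\frac{1+r}{|O|}+\frac1d\Big)\le\frac{C_\lambda}d.\qquad∎$$
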